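\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bfa}{\mathbf{a}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{RHproblem}[theorem]{RH problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{On pole-free solutions of Douglas's string equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1990, M. Douglas described the minimal models of two-dimensional gravity by pairs of differential operators, of coprime orders $p<q$, whose commutator is a constant. The solutions of this string equation typically have poles. Real solutions without real poles are known for $p=2$, where the equation gives the Painlev\'e I hierarchy. We determine all orders for which a self-adjoint solution without real poles exists: there is one unless $p$ is even and $q\equiv -1$ or $q\equiv p+1 \pmod{2p}$. Existence comes from a vanishing lemma for a $p\times p$ Riemann--Hilbert problem. Nonexistence comes from a study of the direct problem in which nothing is assumed at infinity. The same study gives uniqueness for $p=2$ and for $(p,q)=(3,5)$. In particular, it proves the uniqueness part of Dubrovin's conjecture on the fourth-order analog of Painlev\'e I. We also find a two-parameter family of real pole-free solutions of the string equation of the Ising model.
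\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
In 1990, Michael Douglas \cite{Douglas} proposed that two-dimensional gravity coupled to the $(p,q)$ minimal model is governed by the \emph{string equation}
\begin{equation}\label{string}
[P,L]=i,\qquad L=D^p+\sum_{j=0}^{p-2}u_j(x)D^j,\qquad P=D^q+\sum_{j=0}^{q-1}v_j(x)D^j,
\end{equation}
where $D=-i\partial_x$ and $2\le p<q$ are coprime. This is a system of nonlinear ordinary differential equations for the coefficients. The cases $(2,3)$, $(2,5)$, and $(3,4)$ correspond to pure gravity, the Yang--Lee singularity, and the Ising model, and the cases $(p,p+1)$ form the unitary series, see \cite{DGZ}. Up to a factor, $u_{p-2}$ is the specific heat, which should be real and finite. We call $(L,P)$ a \emph{pole-free solution of order $(p,q)$} if $L$ and $P$ are formally self-adjoint, have smooth coefficients on all of $\R$, and satisfy \eqref{string}.

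The purpose of this paper is to decide for which orders a pole-free solution exists. We also prove that it is unique in the most studied cases.

\subsection{Background}
For $(p,q)=(2,3)$, equation \eqref{string} is Painlev\'e I, whose real solutions all have real poles. For $(p,q)=(2,5)$ it is, after an integration and a scaling,
\begin{equation}\label{PI2}
x=Tu-\Big(\frac{u^3}{6}+\frac{u_x^2+2uu_{xx}}{24}+\frac{u_{xxxx}}{240}\Big).
\end{equation}
Br\'ezin, Marinari, and Parisi \cite{BMP} found a real pole-free solution of this equation numerically. Moore \cite{Moore} recast string equations as isomonodromic deformations and explained, for $p=2$ and prescribed behavior at infinity, the difference between $q\equiv1$ and $q\equiv3 \pmod 4$; see also Kapaev \cite{Kapaev}.

Equation \eqref{PI2} reappeared in Dubrovin's work on the universality of wave breaking \cite{Dubrovin}, where it is conjectured to have exactly one real solution that is smooth on $\R$. Claeys and Vanlessen \cite{CV} proved existence, and Claeys \cite{Claeys} extended their theorem to all orders $(2,4k+1)$. The uniqueness arguments known to us prescribe the asymptotics as $x\to\pm\infty$.

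For $p\ge3$, the formal solutions are well understood \cite{DGZ,KS}. The case $(3,4)$ was derived in \cite{BDKS,CGM}, and its isomonodromic structure was studied by Hayford \cite{Hayford}. We know of no earlier theorem on the existence or nonexistence of pole-free solutions for any $p\ge3$.

\subsection{Global solutions}
Our approach is modeled on the construction by Charlier and Lenells \cite{CL} of global solutions of the ill-posed Boussinesq equation. They require the part of the scattering data that would destroy the solution to vanish, and they solve the resulting third-order Riemann--Hilbert (RH) problem by means of a vanishing lemma. That lemma has its roots in \cite{DTT,BDT}. Its proof keeps only some of the terms of a Hermitian pairing, so as to get an analytic function of the eigenvalue $\lambda$ with a sign on the real line.

For \eqref{string}, the scattering data are Stokes multipliers, attached to pairs of $p$th roots of $\lambda$. The multipliers to be removed are those that couple a root in the upper half-plane to a root in the lower half-plane. Once they are gone, a vanishing lemma holds for every $p$.

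Two new issues arise. First, Stokes multipliers cannot be chosen freely, because they obey a cyclic relation. Solving this relation is what produces the congruences in our main theorem. Second, to prove nonexistence and uniqueness we must show that \emph{every} pole-free solution has decoupled data. For this we prove an a priori bound on the growth of such solutions.

\subsection{Description of main results}
There are five theorems.
\begin{enumerate}[$-$]
\item Theorem \ref{directth} treats the direct problem. It bounds the growth of any pole-free solution and shows that its eigenfunctions decouple.
\item Theorem \ref{inverseth} treats the inverse problem. It produces a pole-free solution from any admissible data.
\item Theorem \ref{mainth} lists the orders for which a pole-free solution exists.
\item Theorem \ref{uniqueth} gives uniqueness for the orders $(2,4k+1)$ and $(3,5)$.
\item Theorem \ref{isingth} concerns the unitary series and the Ising model.
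\end{enumerate}
Reality always means formal self-adjointness here. For $p\ge3$, one could instead ask for real coefficients in the powers of $\partial_x$. We do not classify such solutions, although those of Theorem \ref{isingth} are real in both senses. We also do not compute asymptotics as $x\to\pm\infty$.

\subsection{Organization of the paper}
Section \ref{mainsec} contains the statements. The direct and inverse problems occupy Sections \ref{directsec} and \ref{inversesec}. Theorems \ref{mainth}, \ref{uniqueth}, and \ref{isingth} are proved in Sections \ref{existsec}, \ref{uniquesec}, and \ref{isingsec}.

\subsection{Notation}
\begin{enumerate}[$-$]
\item $n=p+q$, and $\C_\pm=\{\pm\im\lambda>0\}$.
\item $X^*$ is the adjoint of a matrix or an operator, $X^{-*}=(X^*)^{-1}$, and $E_{lm}$ are the matrix units. For a scalar series, $g^*(\xi)=\overline{g(\bar\xi)}$. The differential part of a pseudodifferential operator $Q$ is $Q_+$, see \cite{Dickey}.
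\item For $\varphi=\arg\lambda\in[0,\pi]$, the roots $\xi_1,\dots,\xi_p$ of $\xi^p=\lambda$ and their fractional powers are fixed by
\[
\arg\xi_m=\frac{(m-1)\pi+\varphi}{p}\quad(m\text{ odd}),\qquad \arg\xi_m=\frac{\varphi-m\pi}{p}\quad(m\text{ even}).
\]
For $\lambda\in\C_+$, we thus have $\xi_m\in\C_+$ exactly when $m$ is odd. At $\varphi=0$, we have $\xi_1>0$ and $\xi_{2j+1}=\bar\xi_{2j}$. At $\varphi=\pi$, we have $\xi_{2j}=\bar\xi_{2j-1}$. If $\xi_p$ is left unpaired, it is negative.
\item $h_m(\varphi)=\sin(n\arg\xi_m)$. A ray in $\C_+$ is \emph{generic} if $h_1,\dots,h_p$ are distinct on it. As $\gcd(n,p)=1$, all but finitely many rays are generic, and at $\varphi=0,\pi$ we have $h_m=0$ only if $\xi_m$ is real. Note that
\begin{equation}\label{rotate}
h_m(\varphi+\pi p/n)=-h_m(\varphi).
\end{equation}
\item $\Sigma=\diag(1,-1,1,\dots)$. A $p\times p$ matrix \emph{preserves parity} if it commutes with $\Sigma$.
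\item With $\sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, the $p\times p$ matrices $J_0$ and $J_\pi$ are
\begin{align*}
J_0&=1\oplus\sigma\oplus\dots\oplus\sigma, & J_\pi&=\sigma\oplus\dots\oplus\sigma\oplus1 && (p\text{ odd}),\\
J_0&=1\oplus\sigma\oplus\dots\oplus\sigma\oplus(-1), & J_\pi&=\sigma\oplus\dots\oplus\sigma && (p\text{ even}).
\end{align*}
\end{enumerate}

\section{Main results}\label{mainsec}

\subsection{The direct problem}
Equation \eqref{string} is the compatibility condition of
\begin{equation}\label{lax}
Lf=\lambda f,\qquad \partial_\lambda f=iPf.
\end{equation}
The solutions of \eqref{lax} are entire in $\lambda$ and form a space $\cS$ of dimension $p$. For $t\in\R^{n-1}$, put
\[
\theta(\xi)=x\xi+\sum_{j=1}^{n}t_j\xi^j,\qquad t_n:=\frac pn .
\]
We say that $f\in\cS$ has \emph{index $m$} on a ray if, at $x=0$ and as $\lambda\to\infty$ on the ray,
\begin{equation}\label{index}
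D^jf=\xi_m^{\,j-\frac{p-1}{2}}e^{i\theta(\xi_m)}(1+o(1)),\qquad 0\le j<p.
\end{equation}
Here $t$ is given by part $(i)$ of the next theorem.

\begin{theorem}[Properties of pole-free solutions]\label{directth}
Every pole-free solution has the following properties.
\begin{enumerate}[$(i)$]
\item There is a unique $t\in\R^{n-1}$ such that \eqref{lax}, with $\lambda=\xi^p$, has a formal solution of the form $\xi^{-(p-1)/2}e^{i\theta(\xi)}(1+\sum_{j\ge1}k_j(x)\xi^{-j})$. Moreover,
\begin{equation}\label{Pformula}
P=\sum_{j=p}^n\frac{jt_j}{p}\,\big(L^{(j-p)/p}\big)_+ .
\end{equation}
\item $|\partial_x^ku_j(x)|\le C_k(1+|x|)^{(p-j+k)/(n-1)}$ for all $j$ and $k$.
\item There is a decomposition $\cS=\cW_+\oplus\cW_-$ such that, on every generic ray, each nonzero element of $\cW_+$ is a multiple of a solution of odd index, and each odd index occurs in $\cW_+$. The same holds for $\cW_-$ and the even indices.
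\end{enumerate}
\end{theorem}

We call $t_1,\dots,t_{n-1}$ the \emph{times} of the solution. The times $t_p,\dots,t_{n-1}$ are the parameters of the equation, and $t_1,\dots,t_{p-1}$ are constants of integration. A translation in $x$ shifts $t_1$ by the same amount and fixes the other times.

\subsection{The inverse problem}
Fix angles $0<\varphi_0<\varphi_1<\dots<\varphi_N<\pi$ with $\varphi_0<\frac{\pi p}{2n}$.

\begin{definition}\label{datadef}
Matrices $S_0,\dots,S_N,H_0,H_\pi$ of size $p\times p$ are \emph{admissible data} if:
\begin{enumerate}[$(a)$]
\item $S_0=I+sE_{1p}$, where $|s|\le1$, and $s=0$ if $p$ is odd.
\item For $\nu\ge1$, $S_\nu$ preserves parity, and $(S_\nu-I)_{lm}=0$ unless $h_l(\varphi_\nu)>h_m(\varphi_\nu)$.
\item For $\varphi\in\{0,\pi\}$, $H_\varphi=J_\varphi+\Delta_\varphi$, where $\Delta_\varphi$ is diagonal, $\Sigma\Delta_\varphi\ge0$, and $(\Delta_\varphi)_{mm}=0$ unless $h_m(\varphi)>0$.
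\item The cyclic relation $H_0=SH_\pi S^*$ holds, where $S=S_0S_1\cdots S_N$.
\end{enumerate}
\end{definition}

For $\lambda\in\C_+$, let $G(\lambda)$ be the product $S_0S_1\cdots$ of those $S_\nu$ for which $\varphi_\nu<\arg\lambda$. In the lower half-plane, put $G(\bar\lambda)=H_0G(\lambda)^{-*}$ and $\arg\xi_m(\bar\lambda)=-\arg\xi_m(\lambda)$. Let $\cH=\cH(x,t)$ be the space of entire row vectors $f(\lambda)$ for which there is a formal Laurent series $\hat f$ in $\xi^{-1}$ such that
\begin{equation}\label{Hdef}
\big(f(\lambda)G(\lambda)\big)_m\sim\xi_m^{-\frac{p-1}{2}}e^{i\theta(\xi_m)}\hat f(\xi_m),\qquad\lambda\to\infty,\quad m=1,\dots,p,
\end{equation}
uniformly in $\arg\lambda$. The following is an RH problem for $\psi G$ with constant jumps.

\begin{RHproblem}\label{RH}
Find $\psi\in\cH$ such that $\hat\psi=1+\sum_{j\ge1}k_j\xi^{-j}$ for some coefficients $k_j(x,t)$.
\end{RHproblem}

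\begin{theorem}[Solution of the inverse problem]\label{inverseth}
For any admissible data, RH problem \ref{RH} has a unique solution for all $(x,t)\in\R^n$, and this solution is real analytic in $(x,t)$. Let $K=1+\sum k_jD^{-j}$. Then $L=KD^pK^{-1}$ and the operator \eqref{Pformula} form a pole-free solution with times $t$. Moreover,
\begin{equation}\label{GD}
\partial_{t_j}L=i\big[(L^{j/p})_+,L\big],\qquad 1\le j<n.
\end{equation}
\end{theorem}

For $p=3$ and $j=2$, equation \eqref{GD} is the ill-posed Boussinesq equation of \cite{DTT}. The theorem solves it globally in both time directions.

\subsection{Existence and nonexistence}
We call $(p,q)$ \emph{exceptional} if $p$ is even and
\[
q\equiv-1\pmod{2p}\qquad\text{or}\qquad q\equiv p+1\pmod{2p}.
\]

\begin{theorem}[Classification]\label{mainth}
Let $2\le p<q$ be coprime. If $(p,q)$ is exceptional, there is no pole-free solution of order $(p,q)$. Otherwise there is a pole-free solution with times $t$ for every $t\in\R^{n-1}$.
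\end{theorem}

For $p=2$, the exceptional orders are those with $q\equiv3\pmod4$, and the existence statement is the theorem of \cite{CV,Claeys}.

\subsection{Uniqueness}
\begin{theorem}[Uniqueness]\label{uniqueth}
Let $(p,q)=(2,4k+1)$ with $k\ge1$, or let $(p,q)=(3,5)$. For each $t\in\R^{n-1}$, there is exactly one pole-free solution with times $t$.
\end{theorem}

\begin{corollary}[Dubrovin's conjecture]\label{dubcor}
For each $T\in\R$, the solution of \eqref{PI2} constructed in \cite{CV} is the only real solution that is smooth on $\R$.
\end{corollary}

\subsection{The unitary series}
We call a solution \emph{symmetric} if $i^pL$ and $i^qP$ map real functions to real functions.

\begin{theorem}[Symmetric solutions]\label{isingth}
If $p$ is odd and $q$ is even, there is a symmetric pole-free solution with times $t$ whenever $t_2=t_4=\dots=0$. Hence a symmetric pole-free solution of order $(p,p+1)$ exists if and only if $p$ is odd. The string equation of the critical Ising model,
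\begin{equation}\label{ising}
\tfrac1{12}w_{xxxx}-\tfrac34ww_{xx}-\tfrac38w_x^2+\tfrac12w^3=x,
\end{equation}
has a family of distinct real solutions, all smooth on $\R$, parametrized by $\R\times[0,\infty)$.
\end{theorem}

\section{The direct problem}\label{directsec}
We will need to rescale. We therefore consider self-adjoint operators of the form \eqref{string}, smooth on $\R$, with $[P,L]=i\hbar$ for some constant $\hbar\ge0$.

\subsection{Lax pair}
The \emph{jet} of $f$ is $\bff=(f,Df,\dots,D^{p-1}f)^T$, with components numbered from $0$. There are unique expansions
\[
D^jP=\sum_{k=0}^{p-1}\sum_{r\ge0}A_{jk}^r(x)D^kL^r,\qquad 0\le j<p.
\]
Let $A(x,\lambda)=\sum_r\lambda^rA^r(x)$. If $Lf=\lambda f$, then $Pf$ has jet $A\bff$, and $D\bff=U\bff$. Here $U=\Lambda-\sum_ju_jE_{p-1,j}$ and $\Lambda=\lambda E_{p-1,0}+\sum_jE_{j,j+1}$. The relation $(L-\lambda)Pf=-i\hbar f$ gives
\begin{equation}\label{zerocurv}
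A_x=i[U,A]+\hbar E_{p-1,0}.
\end{equation}
For $\hbar=1$, this is the compatibility condition of $\bff_x=iU\bff$ and $\bff_\lambda=iA\bff$, which is the system \eqref{lax}.

Give $\xi,\lambda,\hbar,\partial_x^ku_j,\partial_x^kv_j$ the weights $1,p,n,p-j+k,q-j+k$. Then $A^r_{jk}$ has weight $q+j-k-pr\ge0$, and the coefficients of weight zero make up the matrix $\Lambda^q$. Let $\bfa(x)$ be the vector of the coefficients of positive weight. Let $M(x)$ be the largest of the numbers $|a(x)|^{1/w}$, where $a$ runs over the components of $\bfa$ and $w$ is the weight of $a$.

The Lagrange form $[f,g]=[f,g]_L$ is the sesquilinear differential expression defined by
\begin{equation}\label{lagrange}
\partial_x[f,g]=i\big(Lf\,\bar g-f\,\overline{Lg}\big).
\end{equation}
It equals $\mathbf g^*B\bff$, where $B(x)$ is Hermitian and $B_{jk}$ is a differential polynomial in the coefficients of $L$ of weight $p-1-j-k$. We have $B_{jk}=1$ for $j+k=p-1$ and $B_{jk}=0$ for $j+k\ge p$. Hence $B$ has signature $(\lceil p/2\rceil,\lfloor p/2\rfloor)$.

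For arbitrary $f$ and $g$, the expression $[Pf,g]_L-[f,Pg]_L-[Lf,g]_P+[f,Lg]_P$ has derivative zero. Being local, it vanishes. Taking $Lf=\lambda f$ and $Lg=\bar\lambda g$, we find
\begin{equation}\label{Asym}
BA(\lambda)=A(\bar\lambda)^*B.
\end{equation}
For $\hbar=1$, it follows that the Hermitian form $\langle f,g\rangle=[f(\cdot,\lambda),g(\cdot,\bar\lambda)](x)$ on $\cS$ depends neither on $x$ nor on $\lambda$.

\subsection{Formal eigenfunctions}
The equation $Lf=\xi^pf$ has a formal solution $f=e^{ix\xi}(1+O(\xi^{-1}))$. Any solution of the form $e^{ix\xi}$ times a Laurent series in $\xi^{-1}$ is a multiple of $f$ by a series independent of $x$. Since $\hbar\partial_\lambda-iP$ commutes with $L-\lambda$, we get
\begin{equation}\label{cxi}
(\hbar\partial_\lambda-iP)f=c(\xi)f,\qquad c(\xi)=-i\xi^q+\cdots.
\end{equation}
Let $y_j=D^jf/f$ and $y=(y_0,\dots,y_{p-1})^T$. By \eqref{cxi}, there is a scalar series $\mu$ such that
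\begin{equation}\label{yeq}
Ay+i\hbar\,\partial_\lambda y=\mu y,\qquad y_0=1,\qquad y_j=\xi^j(1+O(\xi^{-1})).
\end{equation}
The recursion $y_{j+1}=(D+y_1)y_j$ shows that $y_j=D^{j-1}y_1+R_j(y_1,\dots,y_{j-1})$ for universal homogeneous polynomials $R_j$. Therefore
\begin{equation}\label{yrel}
y_1=\xi+O(\xi^{-1}),\qquad y_j=R_j(y_1,\dots,y_{j-1})+O(\xi^{-1}),\quad j\ge2.
\end{equation}

\begin{lemma}\label{odelemma}
The vector $\bfa'$, the coefficients of $L$ and $P$, and all their derivatives are universal weighted homogeneous polynomials in $(\bfa,\hbar)$.
\end{lemma}
\begin{proof}
The eigenvalues $\xi_m^q$ of $\Lambda^q$ are simple, and the term $i\hbar\partial_\lambda y$ in \eqref{yeq} has relative order $\xi^{-n}$. So at each $x$, \eqref{yeq} determines the coefficients of $y$ recursively, as homogeneous polynomials in $(\bfa,\hbar)$. By \eqref{yrel}, the equation $Lf=\xi^pf$ gives
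\[
\sum_{j=0}^{p-2}u_jy_j=\xi^p-R_p(y_1,\dots,y_{p-1})+O(\xi^{-1}).
\]
This is a unitriangular system for the $u_j$, so they are such polynomials too. The remaining claims follow from \eqref{zerocurv} and $P=\sum A^r_{0k}D^kL^r$.
\end{proof}

\subsection{Weyl subspaces}
For $\lambda\notin\R$, let $W_\pm(\lambda)$ be the space of solutions of $Lf=\lambda f$ that are square integrable near $\pm\infty$. We identify solutions with their jets at a fixed point $x$.

\begin{lemma}\label{weyllemma}
Suppose $M(x)\le C(1+|x|)^{1/(n-1)}$. The following hold for $\lambda\in\C_+$.
\begin{enumerate}[$(a)$]
\item $\C^p=W_+(\lambda)\oplus W_-(\lambda)$, and $\pm[\cdot,\cdot]$ is positive definite on $W_\pm(\lambda)$.
\item $W_\pm(\lambda)$ is analytic in $\lambda$ and invariant under $\hbar\partial_\lambda-iA$.
\item As $\lambda\to\infty$ on a ray, $\diag(|\lambda|^{-j/p})W_\pm(\lambda)$ tends to the span of the vectors $(e^{ij\arg\xi_m})_{j=0}^{p-1}$, where $m$ is odd for $W_+$ and even for $W_-$.
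\end{enumerate}
\end{lemma}
\begin{proof}
We treat $W_+$; the argument for $W_-$ is the same.

$(a)$ By \eqref{lagrange}, $\partial_x[f,f]=-2\im\lambda\,|f|^2$. So the compact sets of subspaces of dimension $\lceil p/2\rceil$ on which $[f,f](x)\ge0$ decrease as $x$ grows. Their intersection is nonempty, and each subspace in it is contained in $W_+(\lambda)$.

Let $f\in W_+(\lambda)$ and $I(R)=\int_R^\infty|f|^2$. Let $R$ be large and $\varrho=R^{1/(n-1)}$. On $[R,3R]$, the equation $Lf=\lambda f$ has bounded coefficients in the variable $\varrho x$. Hence
\begin{equation}\label{interior}
|D^jf(x)|^2\le C\varrho^{2j+1}\int_x^{x+1/\varrho}|f|^2,\qquad R\le x\le2R,\quad j<p.
\end{equation}
It follows that $\int_R^{2R}|[f,f]|\,dx\le C\varrho^{p-1}I(R)$. As $\varrho^{p-1}=o(R)$, the monotone function $[f,f]$ tends to zero. Thus $[f,f](x)=2\im\lambda\,I(x)$, and the form is positive definite on $W_+(\lambda)$. In view of the signature of $B$,
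\begin{equation}\label{char}
\text{$W_+(\lambda)$ is the only subspace of dimension $\lceil p/2\rceil$ on which $[f,f](x)\ge0$ for all $x$.}
\end{equation}
Together with the analogous facts for $W_-$, this gives $(a)$. We also obtain $I(2R)\le C\varrho^{p-1}R^{-1}I(R)$. So $I$ decays faster than any power, and by \eqref{interior} and the equation, so do all derivatives of $f$.

$(b)$ In the same way, $W_+(\bar\lambda)$ has dimension $\lfloor p/2\rfloor$ and consists of rapidly decaying solutions. Hence $W_+(\lambda)$ is its orthogonal complement for $[\cdot,\cdot]$.

By \eqref{char}, $W_+$ is continuous in $\lambda$. Given $f\in W_+(\lambda)$ and $z$ near $\lambda$, let $f_z\in W_+(z)$ be the solution with $\bff_z-\bff\in W_-(\lambda)$. As $z\to\lambda$, $f_z$ stays bounded in $L^2(x,\infty)$ and tends to $f$ locally uniformly, hence weakly. For $g\in W_+(\bar\lambda)$, \eqref{lagrange} gives
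\[
\mathbf g^*B\,\frac{\bff_z-\bff}{z-\lambda}=-i\int_x^\infty f_z\bar g,\qquad \mathbf g^*B\,iA\bff=-i\hbar\int_x^\infty f\bar g.
\]
The pairing of $W_-(\lambda)$ with $W_+(\bar\lambda)$ is nondegenerate. So $\bff_z$ has a complex derivative at $z=\lambda$, and there $\hbar\partial_z\bff_z-iA\bff\in W_+(\lambda)$.

$(c)$ Rescale $x$ around the fixed point by the factor $|\lambda|^{1/p}$. The equation converges locally smoothly to $D^pf=e^{i\varphi}f$. Any limit of the rescaled subspaces has the property \eqref{char} for that equation. It is therefore spanned by the exponentials that decay at $+\infty$.
\end{proof}

\subsection{An a priori bound}
\begin{lemma}\label{liouville}
If $\hbar=0$, $M$ is bounded, and $\det(\mu-A)=\mu^p-\lambda^q$, then $\bfa=0$.
\end{lemma}
\begin{proof}
Fix $x$. For $\xi\neq0$, the spectral projection of $A(\xi^p)$ for the simple eigenvalue $\xi^q$ is the Laurent polynomial
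\[
\Pi(\xi)=\frac1p\sum_{j=0}^{p-1}\xi^{-qj}A(\xi^p)^j .
\]
By Lemma \ref{weyllemma}$(b)$ and $(c)$, $W_+(\lambda)$ and $W_-(\lambda)$ are the sums of the ranges of $\Pi(\xi_m)$ over odd and over even $m$. By part $(a)$, for each $f\in\C^p$ the analytic function
\[
F(\lambda)=\sum_m(-1)^{m-1}[\Pi(\xi_m)f,f]
\]
has nonnegative real part in $\C_+$. By the Herglotz representation, the boundary values of $\re F$ are locally integrable on $\R$.

Let $\lambda>0$. By \eqref{Asym}, the adjoint of $\Pi(\xi)$ for $[\cdot,\cdot]$ is $\Pi(\bar\xi)$. So a pair of conjugate roots contributes nothing to $\re F$. A real root contributes $(-1)^{m-1}[\Pi(\xi_m) f,\Pi(\xi_m) f]$, which is nonnegative by $(a)$ and continuity. Hence $\xi^{p-1}[\Pi(\xi)f,f]$ is integrable on $(0,1)$. By polarization, $p\xi^{p-1}\Pi(\xi)$ is a polynomial.

Its $(0,p-1)$ entry tends to $1$ as $\xi\to\infty$, as it does for $A=\Lambda^q$, so that entry equals $1$. Its last column is therefore the eigenvector $y$, and $y$ is a polynomial. By \eqref{yrel}, $y_1=\xi$. This holds for every $x$, so $y_j=\xi^j$. Now $Ay=\xi^qy$ gives $A=\Lambda^q$.
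\end{proof}

\begin{lemma}\label{growth}
Every pole-free solution satisfies $M(x)\le C(1+|x|)^{1/(n-1)}$.
\end{lemma}
\begin{proof}
We use a doubling argument of the kind found in \cite{PQS}. Each coefficient $b(x)$ of the polynomial $\det(\mu-A)-\mu^p+\lambda^q$ in $(\lambda,\mu)$ is a homogeneous polynomial in $\bfa$ of some weight $w>0$. By \eqref{zerocurv}, $b'=\partial b/\partial A^0_{p-1,0}$. This is either zero or homogeneous of weight $w-n+1\ge0$. With $\bar M(r)=\max_{|x|\le r}M(x)$, we get
\begin{equation}\label{bbound}
|b(x)|\le|b(0)|+Cr\bar M(r)^{w-n+1},\qquad|x|\le r.
\end{equation}

If the lemma fails, there are $r_k\ge1$ with $\bar M(r_k)^{n-1}/r_k\to\infty$. Let $\ell_k=\bar M(r_k)^{1/2}$. Starting from $r=r_k$, replace $r$ by $r+\ell_k/\bar M(r)$ as long as this more than doubles $\bar M$. For large $k$, the increments add up to at most $2/\ell_k\le1$, so the process stops at some $r_k'\le r_k+1$.

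Choose $|x_k|\le r_k'$ with $M(x_k)=\bar M(r_k')=:M_k$. In the variable $X=M_k(x-x_k)$, the pair $(M_k^{-p}L,M_k^{-q}P)$ has $\hbar=M_k^{-n}$. Its function $M$ equals $1$ at $X=0$ and is at most $2$ for $|X|\le\ell_k$. By Lemma \ref{odelemma}, a subsequence converges locally smoothly to a pair with $\hbar=0$, $M(0)=1$, and $M\le2$. By \eqref{bbound}, the limit has characteristic polynomial $\mu^p-\lambda^q$ at $X=0$, and hence everywhere. This contradicts Lemma \ref{liouville}.
\end{proof}

\subsection{Proof of Theorem \ref{directth}}
Multiply the series $f$ in \eqref{cxi} by $\exp(-\int c\,d\lambda)$. This gives a formal solution $\xi^\gamma e^{i\theta}(1+O(\xi^{-1}))$ of \eqref{lax}, with uniquely determined complex constants $\gamma$ and $t_j$. The formal Wronskian of its $p$ branches is a constant times $\lambda^{\gamma+(p-1)/2}e^{i\sum_m\theta(\xi_m)}(1+O(\xi^{-1}))$. Its logarithmic derivative is the polynomial $i\tr A$, so $\gamma=-(p-1)/2$.

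By \eqref{Asym}, the pairing $e^{i(\theta-\theta^*)}(p+O(\xi^{-1}))$ of the formal solution with itself is constant. So $t$ is real. The difference of the two sides of \eqref{Pformula} is a differential operator that multiplies the formal solution by $O(\xi^{-1})$, so it is zero. This proves $(i)$. Part $(ii)$ follows from Lemmas \ref{odelemma} and \ref{growth}.

By Lemmas \ref{growth} and \ref{weyllemma}$(b)$, there are subspaces $\cW_\pm\subset\cS$ whose values at each $\lambda\in\C_+$ form $W_\pm(\lambda)$. We use the classical theorem that a linear system whose leading coefficient at infinity has distinct eigenvalues has, in any sufficiently narrow sector, a fundamental solution asymptotic to the formal one \cite[Theorem 12.3]{Wasow}. It applies to $\bff_\lambda=iA\bff$ in the variable $\xi$, after conjugation by $\diag(\xi^j)$. So near any direction in $[0,\pi]$ there is a \emph{local basis} $\phi_1,\dots,\phi_p$ of $\cS$ in which $\phi_m$ satisfies \eqref{index}.

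On a generic ray, a nonzero sum $\sum c_l\phi_l$ is $c_m$ times a solution of index $m$, where $m$ minimizes $h_l$ among the $l$ with $c_l\ne0$. If the sum lies in $\cW_+$, then $m$ is odd by Lemma \ref{weyllemma}$(c)$. By Gaussian elimination, the number of indices occurring in $\cW_+$ is $\dim\cW_+=\lceil p/2\rceil$. The same reasoning applies to $\cW_-$, which proves $(iii)$. \qed

\smallskip
For later use, consider a local basis near $\varphi\in\{0,\pi\}$. Letting $\lambda\to\infty$ along the real axis, we find
\begin{equation}\label{gram}
\langle\phi_l,\phi_m\rangle=0\ \text{ if }h_l(\varphi)+h_m(\varphi)>0,\qquad
\langle\phi_l,\phi_m\rangle=p\,(J_\varphi)_{lm}\ \text{ if }\xi_m=\bar\xi_l .
\end{equation}

\section{The inverse problem}\label{inversesec}
Fix admissible data. The use of the space $\cH$ follows the Grassmannian approach to string equations \cite{KS}.

\subsection{A solution near infinity}\label{localsubsec}
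Let $\Phi_0(\lambda)$, $\lambda\notin\R$, be the matrix with entries $\xi_m^{j-(p-1)/2}e^{i\theta(\xi_m)}$, where $0\le j<p$ and $1\le m\le p$. Its lower boundary value equals the upper one times $J_0$ on $\R_+$, and times $J_\pi$ on $\R_-$. Let $\Gamma$ be the union of $\R$ and the rays $\arg\lambda=\pm\varphi_\nu$, and let $Z=\Phi_0G^{-1}$.

On each ray of $\Gamma$, the jump $V=Z_-Z_+^{-1}$ has the form $\Phi_0Y^{\pm1}\Phi_0^{-1}$. Here $Y$ is $S_\nu$, $S_\nu^*$, $I+\Delta_0J_0$, or $I+\Delta_\pi J_\pi$; the last case uses the cyclic relation. By Definition \ref{datadef}, $(Y-I)_{lm}=0$ unless $\im\xi_l^n>\im\xi_m^n$ on the ray. Hence $V=I+O(e^{-c|\lambda|})$ in a sector around the ray, uniformly for $(x,t)$ in bounded subsets of $\C^n$.

For large $R$, the problem $Q_+=Q_-V$ on $\Gamma\cap\{|\lambda|\ge R\}$, with $Q(\infty)=I$, is thus a small-norm RH problem \cite[Chapter 8]{FIKN}. Its solution is given by a Neumann series and is analytic in $(x,t)$. Since $V$ is analytic, the rays can be bent. So the expansion $Q\sim I+\sum Q_j\lambda^{-j}$ holds uniformly in slightly enlarged sectors, and it can be differentiated in $\lambda$, $x$, and $t$.

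The matrix $\Phi=QZ$ has no jumps. After increasing $R$, it is analytic and invertible for $|\lambda|>R$. Its determinant is a constant times $e^{i\sum_m\theta(\xi_m)}\det Q$, and the exponent is a polynomial in $\lambda$. So $\det\Phi$ has winding number zero.

An entire row vector $f$ lies in $\cH$ if and only if $g=f\Phi^{-1}$ is meromorphic at infinity. In that case,
\begin{equation}\label{fhat}
\hat f(\xi)=g(\xi^p)\Big(I+\sum_{j\ge1} Q_j\xi^{-pj}\Big)(1,\xi,\dots,\xi^{p-1})^T.
\end{equation}
In particular, $\hat f=0$ implies $f=0$.

\subsection{A vanishing lemma}
\begin{lemma}\label{vanishing}
Let $(x,t)$ be real. If $f\in\cH$ and $\hat f=O(\xi^{-1})$, then $f=0$.
\end{lemma}
\begin{proof}
Consider the entire function
\[
F(\lambda)=f(\lambda)\,S_0\Sigma S_0^{-1}H_0\,f(\bar\lambda)^*.
\]
Since $G(\lambda)G(\bar\lambda)^*=H_0$, for $\lambda\in\C_+$ we have
\[
F(\lambda)=(fG)(\lambda)\,\Sigma'\,(fG)(\bar\lambda)^*,\qquad\Sigma'=G(\lambda)^{-1}S_0\Sigma S_0^{-1}G(\lambda).
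\]
If $\arg\lambda>\varphi_0$, then $\Sigma'=\Sigma$, because $S_1,\dots,S_N$ preserve parity. The exponentials in \eqref{Hdef} then cancel in each term of $F$.

If $\arg\lambda<\varphi_0$, then $\Sigma'=\Sigma-2sE_{1p}$. The additional term occurs only for even $p$, where $\xi_p=-\xi_1$ and $n$ is odd. It carries the factor $e^{i(\theta(\xi_1)-\theta(-\xi_1))}$. This factor is bounded, since $\theta$ has real coefficients, $t_n>0$, and $0\le n\arg\xi_1\le\pi/2$.

Thus $F=O(|\lambda|^{-1-1/p})$ in $\overline{\C_+}$, and Cauchy's theorem gives $\int_\R F\,d\lambda=0$.

Let $g=fS_0$ and $H=S_0^{-1}H_0S_0^{-*}$, so that $F=g\Sigma Hg^*$ on $\R$. The nonzero off-diagonal entries of the Hermitian matrix $H$ connect indices of opposite parity. Hence
\[
\re F=\sum_m(-1)^{m-1}H_{mm}|g_m|^2\qquad\text{on }\R.
\]
Here $H_{11}=1-|s|^2$, and $H_{pp}=-1$ if $p$ is even. The other diagonal entries are those of $\Delta_0$. So every term is nonnegative and must vanish. This gives $g_1\equiv0$ if $p$ is odd and $g_p\equiv0$ if $p$ is even. Just above the ray $\arg\lambda=\varphi_0$ we have $g=fG$. Thus $\hat f=0$, and so $f=0$.
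\end{proof}

\subsection{Proof of Theorem \ref{inverseth}}
By Birkhoff's factorization theorem \cite{CG}, $\Phi=\Phi_\infty\lambda^\kappa\Psi$. Here $\Psi$ is entire and invertible, $\Phi_\infty$ is analytic and invertible for $R<|\lambda|\le\infty$, and $\kappa$ is a diagonal integer matrix. The trace of $\kappa$ is the winding number of $\det\Phi$, which is zero.

The rows of $\Psi$ lie in $\cH$. If $\kappa_{jj}>0$, then by \eqref{fhat} the corresponding row contradicts Lemma \ref{vanishing}. So $\kappa=0$, and we may take $\Phi_\infty(\infty)=I$. The first row $\psi$ of $\Psi$ then solves RH problem \ref{RH}, and Lemma \ref{vanishing} gives uniqueness. When $\kappa=0$, the factor $\Phi_\infty^{-1}$ is found by inverting a Toeplitz operator with symbol $\Phi$, which is analytic in $(x,t)$. So $\psi$ is analytic near each real $(x,t)$, and its derivatives in $\lambda,x,t$ lie in $\cH$.

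We have $\hat\psi e^{i\theta}=Ke^{i\theta}$. Let $L^{j/p}=KD^jK^{-1}$, and define $P$ by \eqref{Pformula}. The three vectors
\[
(L_+-\lambda)\psi,\qquad(\partial_\lambda-iP)\psi,\qquad\big(\partial_{t_j}-i(L^{j/p})_+\big)\psi
\]
lie in $\cH$, and their series are $O(\xi^{-1})$. By Lemma \ref{vanishing}, they vanish. Hence $L=L_+$, and \eqref{string} and \eqref{GD} hold.

It remains to prove self-adjointness, for which we use the standard bilinear argument \cite{Dickey}. For $f,g\in\cH$, the entire function $f(\lambda)H_0g(\bar\lambda)^*$ is asymptotic to $\sum_m\xi_m^{1-p}\hat f(\xi_m)\hat g^*(\xi_m)$. It is therefore a polynomial and has no $\lambda^{-1}$ term. In other words, the coefficient of $\xi^{-1}$ in $\hat f\hat g^*$ is zero. For $f=D^j\psi$ and $g=\psi$, this coefficient equals the coefficient of $D^{-1}$ in $D^jKK^*$, as one checks on monomials. Since it vanishes for all $j\ge0$, we have $KK^*=1$. Thus $L^{1/p}$ is self-adjoint, and so are $L$ and $P$. \qed

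\section{Existence and nonexistence}\label{existsec}

\begin{lemma}\label{arith}
Let $p$ be even. Then $(p,q)$ is exceptional if and only if $h_m(\pi)>0$ for every odd $m$.
\end{lemma}
\begin{proof}
For odd $m$, we have $h_m(\pi)=\sin(\pi mn/p)\neq0$. Since $n$ is odd, these numbers sum to $1/\sin(\pi n/p)$. Multiplication by $n$ permutes the odd residues modulo $p$, so their absolute values sum to $1/\sin(\pi/p)$. They are therefore all positive exactly when $\sin(\pi n/p)=\sin(\pi/p)$. This means that $n\equiv1$ or $n\equiv p-1\pmod{2p}$.
\end{proof}

\subsection{Proof of Theorem \ref{mainth}: nonexistence}
Suppose $(p,q)$ is exceptional and a pole-free solution exists. Take a local basis near $\varphi=\pi$. By Lemma \ref{arith}, there $h_m>0$ for odd $m$ and $h_m<0$ for even $m$. By Theorem \ref{directth}$(iii)$, $\cW_+$ is spanned by the $\phi_m$ with $m$ odd. So by \eqref{gram}, the form $\langle\cdot,\cdot\rangle$ vanishes on $\cW_+$.

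Now take a local basis near $\varphi=0$, and let $f\in\cW_+$ have index $1$ on a generic ray with small $\varphi>0$. On that ray $h_p=-h_1<h_1$, while $h_m(0)\neq0$ for $1<m<p$. Hence $f=\phi_1+\sum c_m\phi_m$, where the sum involves only $m$ with $h_m(0)>0$. By \eqref{gram}, $\langle f,f\rangle=p$. This is a contradiction. \qed

\subsection{Proof of Theorem \ref{mainth}: existence}\label{existsubsec}
By Theorem \ref{inverseth}, it suffices to construct admissible data.

\subsubsection*{The data on the real axis}
We first choose $S_0$, $H_0=J_0$, and $H_\pi$ as in Definition \ref{datadef}$(a)$ and $(c)$, together with a parity-preserving permutation matrix $g$, such that
\begin{equation}\label{congr}
S_0^{-1}J_0S_0^{-*}=gH_\pi g^*.
\end{equation}
If $p$ is odd, take $S_0=I$ and $H_\pi=J_\pi$, and let $g$ be the permutation $m\mapsto p+1-m$.

If $p$ is even and $(p,q)$ is not exceptional, Lemma \ref{arith} provides an even $m$ with $h_m(\pi)>0$. Take $s=1$ and $H_\pi=J_\pi-E_{mm}$. With the odd indices listed first,
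\[
S_0^{-1}J_0S_0^{-*}=\begin{pmatrix}0&X\\X^*&-ee^*\end{pmatrix},\qquad
H_\pi=\begin{pmatrix}0&I\\I&-\tilde e\tilde e^*\end{pmatrix},
\]
where $X$ is a permutation matrix and $e,\tilde e$ are coordinate vectors. Choose a permutation matrix $Y$ with $Y\tilde e=e$. Then $g=XY\oplus Y$ satisfies \eqref{congr}.

\subsubsection*{The Stokes matrices}
Because $q>p$, we have $2\pi p/n<\pi$. So we can choose a generic $\varphi_1$ such that $\varphi_2=\varphi_1+\pi p/n$ and $\varphi_3=\varphi_1+2\pi p/n$ are less than $\pi$. We then take $\varphi_0$ small.

Let $\cN$ be the group of matrices that Definition \ref{datadef}$(b)$ allows at $\varphi_1$. After the indices are ordered by the values $h_m(\varphi_1)$, it consists of the matrices that are unitriangular in each of the two parity blocks. By \eqref{rotate}, the groups allowed at $\varphi_2$ and $\varphi_3$ are $\cN^T$ and $\cN$.

Let $\mathcal T$ be the group of invertible diagonal matrices; it normalizes $\cN$ and $\cN^T$. By Gaussian elimination, $\Omega=\cN\cN^T\mathcal T$ is Zariski open and dense among the parity-preserving matrices. So $g\Omega$ meets $\Omega$, and $g\in\Omega\Omega^{-1}$. This means that
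\[
g=g_1g_2g_3\delta,\qquad g_1,g_3\in\cN,\quad g_2\in\cN^T,\quad\delta\in\mathcal T,\quad|\det\delta|=1.
\]

\subsubsection*{Removal of the diagonal factor}
We claim that $\delta=\alpha\beta$ for diagonal matrices with $\alpha J_0\alpha^*=J_0$ and $\beta J_\pi\beta^*=J_\pi$. The conditions are
\[
|\alpha_1|=1,\qquad\alpha_{2j}\bar\alpha_{2j+1}=1,\qquad\beta_{2j-1}\bar\beta_{2j}=1,
\]
together with $|\alpha_p|=1$ for even $p$ and $|\beta_p|=1$ for odd $p$. Put $\alpha_1=1$, and solve successively for $\beta_1,\beta_2,\alpha_2,\alpha_3,\beta_3,\dots$. Only the condition at the index $p$ is left, and it follows from $|\det\delta|=1$.

Now multiply \eqref{congr} by $\alpha^{-1}$ on the left and by $\alpha^{-*}$ on the right. The result is the cyclic relation for the data
\[
\alpha^{-1}S_0\alpha,\qquad\alpha^{-1}g_\nu\alpha\quad(\nu=1,2,3),\qquad J_0,\qquad\beta H_\pi\beta^*.
\]
These data still satisfy $(a)$--$(c)$, so they are admissible. \qed

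\section{Uniqueness}\label{uniquesec}

\begin{lemma}\label{rigid}
Consider two pole-free solutions with the same order and times, and mark the objects belonging to the second by a tilde. Suppose an isometry $\cS\to\tilde\cS$ maps, for each generic ray, some basis with indices $1,\dots,p$ to a basis with the same indices. Then the two solutions coincide.
\end{lemma}
\begin{proof}
Let $\Psi$ and $\tilde\Psi$ be the matrices of jets at $x=0$ of two corresponding bases. The matrix $R=\tilde\Psi\Psi^{-1}$ does not depend on the bases, and it is entire of finite order. By \eqref{index},
\begin{equation}\label{Rasym}
|\lambda|^{(k-j)/p}R_{jk}(\lambda)\to\delta_{jk}
\end{equation}
on each generic ray. The isometry gives $R(\bar\lambda)^*\tilde BR(\lambda)=B$. So $R$ is bounded by a fixed power of $|\lambda|$ on the reflected rays as well. By the Phragm\'en--Lindel\"of principle, $R$ is a polynomial. By \eqref{Rasym}, it is constant and lower unitriangular.

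Hence $\tilde A=RAR^{-1}$ at $x=0$, and \eqref{yeq} gives $\tilde y=Ry$. If $\tilde y_k=y_k$ for all $k<j$, then \eqref{yrel} yields $\sum_{k<j}R_{jk}y_k=O(\xi^{-1})$, so these $R_{jk}$ vanish. By induction, $R=I$ and $\tilde\bfa(0)=\bfa(0)$. The claim now follows from the differential equation for $\bfa$ in Lemma \ref{odelemma}.
\end{proof}

\subsection{Proof of Theorem \ref{uniqueth}}
Existence is part of Theorem \ref{mainth}. For uniqueness, we use the following rule, which is obtained from Theorem \ref{directth}$(iii)$ by expanding in a local basis. As a generic ray is moved in either direction within $\C_+$, an element of $\cW_\pm$ of index $m$ keeps its index, unless $h_l-h_m$ passes from positive to negative values for some $l\equiv m\pmod2$.

\subsubsection*{The orders $(2,4k+1)$}
By the rule, there are $f_1\in\cW_+$ and $f_2\in\cW_-$ of indices $1$ and $2$ on all generic rays. For small $\varphi>0$ we have $h_1>h_2$, so $f_1=\phi_1$ and $\langle f_1,f_1\rangle=2$ by \eqref{gram}. At $\varphi=\pi$ we have $h_2>0>h_1$, so \eqref{gram} gives $\langle f_2,f_2\rangle=0$ and $\langle f_1,f_2\rangle=2$. The Gram matrix of $(f_1,f_2)$ is thus the same for all pole-free solutions, and Lemma \ref{rigid} applies.

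\subsubsection*{The order $(3,5)$}
Here $h_1-h_3=-\sqrt3\cos(\frac{8\varphi}3+\frac{2\pi}3)$. This function is negative on $(\frac{5\pi}{16},\frac{11\pi}{16})$ and positive on the two adjacent intervals. By the rule, there are $f_2\in\cW_-$ and $f_3\in\cW_+$ of indices $2$ and $3$ on all generic rays. There are also $f_1,f_1'\in\cW_+$ of index $1$ for $\varphi<\frac{11\pi}{16}$ and for $\varphi>\frac{5\pi}{16}$, respectively. Comparing them on the middle interval, we get $f_1'=f_1+cf_3$ for some $c\in\C$.

At $\varphi=0$ we have $h_2>h_1=0>h_3$, and at $\varphi=\pi$ we have $h_1>h_3=0>h_2$. Hence \eqref{gram} gives
\begin{gather*}
\langle f_2,f_2\rangle=\langle f_1,f_2\rangle=0,\qquad\langle f_3,f_2\rangle=3,\\
\langle f_1',f_1'\rangle=\langle f_1',f_3\rangle=0,\qquad\langle f_1',f_2\rangle=\langle f_3,f_3\rangle=3.
\end{gather*}
So $c=1$, and the Gram matrix of $(f_1',f_2,f_3)$ is the same for all pole-free solutions. Lemma \ref{rigid} applies again. \qed

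\subsection{Proof of Corollary \ref{dubcor}}
Let $u$ be a smooth real solution of \eqref{PI2} on $\R$. Put $L=D^2-2u$ and $P=(L^{5/2})_+-15TD$. The standard formulas of the KdV hierarchy show that $[P,L]$ is $-30i$ times the derivative of the right-hand side of \eqref{PI2}. Thus $[P,L]=-30i$, and a fixed real scaling of $x$ produces a pole-free solution of order $(2,5)$.

By \eqref{Pformula}, its times $t_2,\dots,t_6$ depend only on $T$, and $t_1$ can be adjusted by a translation. By Theorem \ref{uniqueth}, any two smooth real solutions of \eqref{PI2} are translates of each other. Since the left-hand side of \eqref{PI2} is $x$, the translation is zero. \qed

\section{Symmetric solutions}\label{isingsec}
In this section, we prove Theorem \ref{isingth}. Let $p$ and $n$ be odd, and let $\theta$ be an odd polynomial.

\subsection{A symmetry of the data}
Let $\rho$ be the matrix of the permutation $m\mapsto p+1-m$. It preserves parity, and
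\[
\rho J_0\rho=J_\pi,\qquad\xi_m(-\bar\lambda)=-\overline{\xi_{p+1-m}(\lambda)},\qquad h_m(\pi-\varphi)=h_{p+1-m}(\varphi).
\]
Choose a small generic $\varphi_1$ such that $\varphi_2=\varphi_1+\pi p/n<\pi/2$. Put $\varphi_3=\pi-\varphi_2$ and $\varphi_4=\pi-\varphi_1$. We look for admissible data with
\begin{equation}\label{symdata}
S_3=\rho\bar S_2^{-1}\rho,\qquad S_4=\rho\bar S_1^{-1}\rho,\qquad H_\pi=\rho H_0\rho.
\end{equation}

For such data, $\overline{G(-\bar\lambda)}\rho=\bar S\rho\,G(\lambda)$. In $\C_+$ this follows directly from \eqref{symdata}, and in $\C_-$ it then follows from the cyclic relation. Hence $(-1)^{(p-1)/2}\overline{\psi(-\bar\lambda)}\bar S\rho$ also solves RH problem \ref{RH}. By uniqueness, $\hat\psi^*(-\xi)=\hat\psi(\xi)$, which means that $K$ has real coefficients as a series in $\partial_x^{-1}$. Therefore $iL$ and $P$ are real, and the solution is symmetric.

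\subsection{Construction of symmetric data}
Take $H_0=J_0$. The product $Y=S_1S_2$ can be any element of $\cN\cN^T$. Under \eqref{symdata}, the cyclic relation says that $X=Y\rho\bar Y^{-1}$ satisfies $XJ_0X^*=J_0$.

The parity-preserving matrices with $Y\rho=\bar Y$ make up a real form of the space of all parity-preserving matrices. So one of them, say $Y_0=g_1g_2\delta$, lies in the Zariski open set $\Omega$ of Section \ref{existsubsec}. Let $Y=\alpha Y_0\beta$, where $\alpha,\beta\in\mathcal T$ satisfy $\alpha J_0\alpha^*=J_0$ and $\beta_{p+1-m}=\bar\beta_m$. Then $X=\alpha\bar\alpha^{-1}$ has the required property. Moreover, $Y\in\cN\cN^T$ provided that $\alpha\delta\beta=I$.

To achieve this, put $\alpha_1=e^{i\tau}$ and solve for the entries with indices $1,p,p-1,2,3,p-2,\dots$ in turn. The last entry found is $\beta_{(p+1)/2}$, and it equals a constant times $e^{\pm i\tau}$. We choose $\tau$ so that it is real. This proves the first assertion of the theorem. The second follows because $(p,p+1)$ is exceptional for even $p$.

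\subsection{The Ising model}
Let $(p,q)=(3,4)$ and $t=0$. Then $h_3(0)>0=h_1(0)$. For $\re a=\frac12$ and $d\ge0$, define data by \eqref{symdata} and
\[
S_1=I+aE_{31},\qquad S_2=I-E_{13},\qquad H_0=J_0+dE_{33}.
\]
In the rows and columns $1$ and $3$,
\[
S=\begin{pmatrix}1&-1\\a&\bar a\end{pmatrix}\begin{pmatrix}1&-\bar a\\1&a\end{pmatrix}=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
So the cyclic relation holds, and the data are admissible. The corresponding symmetric solution has the form
\[
L=i\big(\partial_x^3-\tfrac32w\partial_x-\tfrac34w_x\big),\qquad P=(L^{4/3})_+=\partial_x^4-2\partial_xw\partial_x-\tfrac56w_{xx}+\tfrac12w^2,
\]
with $w$ real. A computation shows that $[P,L]$ is $i$ times the derivative of the left-hand side of \eqref{ising}. So a translate of $w$ solves \eqref{ising}.

Finally, we show that $w$ determines $(a,d)$. By \eqref{rotate}, the order of the $h_m$ at $\varphi_2$ is the reverse of their order at $\varphi_1$. So the components of $\psi G$ form the only basis of $\cS$ that satisfies \eqref{index} throughout $\varphi_1\le\arg\lambda\le\varphi_2$. The same is true in the reflected sector. Hence $w$ determines the transition matrix $S_1^{-1}H_0S_1^{-*}$ between these two bases. Its $(3,1)$ and $(3,3)$ entries are $-a$ and $|a|^2+d$. Since all these solutions have $t_1=0$, none is a nontrivial translate of another. Distinct pairs $(a,d)$ therefore give distinct solutions of \eqref{ising}. \qed

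\end{document}
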